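\documentclass{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\gam}{\gamma}
\newcommand{\Gam}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\lam}{\lambda}
\newcommand{\sig}{\sigma}

\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title{On ball quotients of maximal irregularity\\ and the inequality $c_2 \ge 15(q-1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

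\begin{document}

\maketitle

\begin{abstract}
Let $S$ be a smooth compact quotient of the complex $2$-ball with irregularity $q \ge 70$. We prove that
\[
c_2(S) \ge 15(q-1),
\]
that this is sharp for every such $q$, and that $c_2(S) \ge 16(q-5)$ unless equality holds. The surfaces achieving equality are arithmetic and lie in a single commensurability class. Equivalently, we determine the smallest volume of a closed complex hyperbolic $2$-manifold with any given even first Betti number $b_1 \ge 140$; it is $20\pi^2(b_1-2)$. The main step shows that a fibration of a ball quotient has fibers of genus at least $4$, and classifies the fibrations of genus $4$ using Teichm\"uller curves.
\end{abstract}

\section{Introduction}\label{sec:intro}

The geography problem asks which numerical invariants occur for minimal surfaces of general type. On the Bogomolov--Miyaoka--Yau line $c_1^2 = 3c_2$, these surfaces are the \emph{ball quotients} $S = \bbB^2/\Gam$, with $\Gam$ a torsion-free cocompact lattice in $\PU(2,1)$. Their Hodge numbers are determined by the Euler number $c_2$ and the irregularity $q$. Stover \cite{Stover} showed that $q=1$ occurs for every possible value of $c_2$. Our main result determines how large the irregularity can be.

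A \emph{fibration of genus $g$} will mean a surjective holomorphic map to a smooth curve whose general fiber is connected of genus $g$.

\begin{thm}\label{thm:main}
Let $S$ be a ball quotient with irregularity $q \ge 70$. Then
\begin{equation}\label{eq:main}
c_2(S) \ge 15(q-1), \qquad \text{or equivalently} \qquad p_g(S) \ge 6(q-1).
\end{equation}
Equality holds if and only if $S$ has a fibration of genus $4$, and otherwise $c_2(S) \ge 16(q-5)$. For every $q \ge 2$ there is a ball quotient with irregularity $q$ and $c_2 = 15(q-1)$.
\end{thm}

No arithmeticity is assumed. Some lower bound on $q$ is necessary, since there is a ball quotient with $q=7$ and $c_2 = 63$ \cite{Hurwitz, DR}. Linear bounds of this shape are classical. Gromov bounded the Betti numbers of a negatively curved manifold by a multiple of its volume \cite{BGS}, and the inequality $p_g \ge 2q-4$ \cite{Beauville} gives $c_2 \ge 3(q-3)$ for ball quotients. To our knowledge the optimal constant was not known.

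The extremal examples are not new. The first is a $(\bbZ/5)^2$-cover $S_0$ of the quintic del Pezzo surface, branched over its ten lines, with function field given by
\[
y^5 = x(x-1)(x-\lam), \qquad w^5 = \lam(\lam-1).
\]
It is an \'etale quotient of a ball quotient found by Hirzebruch \cite{Hirzebruch, Ishida, BC}. Its lattice is arithmetic, and is commensurable with the Deligne--Mostow lattice over $\bbQ(\zeta_5)$ with five weights equal to $2/5$ \cite{YY, DM}. Catanese and Dettweiler \cite{CD} describe a fibration of genus $4$ of $S_0$ over a curve of genus $2$. The content of Theorem \ref{thm:main} is that nothing does better than the \'etale base changes of this fibration. It rests on the following classification, in which the base curve is arbitrary.

\begin{thm}\label{thm:fibration}
Let $f : S \to B$ be a fibration of genus $g$ of a ball quotient over a curve of genus $b$. Then $g \ge 4$. If $g=4$, then:
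\begin{enumerate}
\item $b \ge 2$, $q(S) = b$, and $c_2(S) = 15(b-1)$.
\item Every smooth fiber has the form $y^5 = x(x-1)(x-\lam)$. There are $3(b-1)$ other fibers. Each is reduced, and consists of two totally geodesic curves of genus $2$ meeting at one node.
\item $S$ and $S_0$ have a common finite \'etale cover. In particular, $S$ is arithmetic.
\end{enumerate}
\end{thm}

Earlier restrictions on fibrations of ball quotients include the theorem of Liu \cite{Liu} and Kapovich \cite{Kapovich} that singular fibers must occur. See \cite{CKY, CCZ} for work on the singular fibers when $c_2$ is small.

The idea of the proof is as follows. When $g \le 4$, the Schwarz lemma forces the nodal fibers to be totally geodesic. The second fundamental forms of the fibers are then a family of quadratic differentials of the largest possible degree, and this makes the base a Teichm\"uller curve. The equality $c_1^2 = 3c_2$ implies that the associated flat surface is tiled by $10$ or $18$ squares. A short combinatorial argument leaves just one tiling. No computer calculation is needed.

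We now restate our results for complex hyperbolic manifolds. With holomorphic sectional curvature $-1$, one has $\vol(S) = \frac{8\pi^2}{3}c_2(S)$.

\begin{cor}\label{cor:volume}
For each even $b_1 \ge 140$, the smallest volume of a closed complex hyperbolic $2$-manifold with first Betti number $b_1$ is $20\pi^2(b_1-2)$. Every such manifold of volume less than $\frac{64\pi^2}{3}(b_1-10)$ attains this minimum and is commensurable with $S_0$.
\end{cor}

For free quotients in place of free abelian ones, there are no exceptional cases.

\begin{cor}\label{cor:free}
For each $r \ge 2$, the smallest volume of a closed complex hyperbolic $2$-manifold whose fundamental group maps onto a free group of rank $r$ is $40\pi^2(r-1)$. Every manifold attaining this minimum is commensurable with $S_0$.
\end{cor}

Finally, the principle that a line bundle of extremal degree detects Teichm\"uller curves is due to M\"oller \cite{Moller} in the case of abelian differentials. See Hu--L\"u--Zuo \cite{HLZ} for very recent work on Arakelov equalities and Kobayashi geodesics. We give a direct proof of the version that we need, Proposition \ref{prop:teich}, by the method that Earle, Kra, and Krushkal \cite{EKK} used to study the Teichm\"uller metric. Pillowcase covers with one cylinder in every rational direction, which appear in the last step, are studied in \cite{AW, AB}.

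\section{Preliminaries}\label{sec:prelims}

\subsection{Curves on ball quotients}

Let $S$ be a ball quotient with canonical class $K$ and holomorphic Euler characteristic $\chi = 1-q+p_g$. Then $K$ is ample, and Noether's formula and the Hodge decomposition give
\begin{equation}\label{eq:invariants}
K^2 = 3c_2 = 9\chi, \qquad h^{1,1} = \chi + 2q.
\end{equation}
The totally geodesic complex curves in $\bbB^2$ are its intersections with affine lines. The following form of the Schwarz lemma is standard.

\begin{lem}\label{lem:schwarz}
An irreducible curve $C \subset S$ of geometric genus $\gam$ satisfies $K \cdot C \le 3(\gam-1)$. In particular, $\gam \ge 2$. Equality holds if and only if the normalization of $C$ is immersed and totally geodesic.
\end{lem}

\begin{proof}
We have $K \cdot C = \frac{3}{4\pi}\mathrm{area}(C)$. The induced metric on the normalization has curvature at most $-1$, with equality everywhere exactly when $C$ is totally geodesic. Gauss--Bonnet gives $\mathrm{area}(C) \le 4\pi(\gam-1) - 2\pi\rho$, where $\rho \ge 0$ is the total order of vanishing of the derivative of the normalization map.
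\end{proof}

\begin{lem}\label{lem:fibers}
Let $F$ be a fiber of a fibration of $S$ of genus $g \le 4$. Then one of the following holds:
\begin{enumerate}
\item $F$ is a multiple of a smooth curve, and the multiplicity divides $g-1$.
\item $g=4$, $F$ is reduced, its only singularity is a single node, and its components are totally geodesic.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F'$ be the reduced curve underlying $F$. If $F'$ is smooth, adjunction gives the first case, so suppose it is singular. Since $K$ is ample and $F'^2 \le 0$,
\[
2p_a(F') - 2 \le K \cdot F' \le K \cdot F = 2g-2.
\]
Thus $p_a(F') \le 4$, and equality forces $g=4$ and $F=F'$.

Let $\gam_1, \dots, \gam_k \ge 2$ be the geometric genera of the components, and let $\nu$ be the sum of the delta invariants of the singular points. Then
\[
p_a(F') = \sum \gam_i + \nu - k + 1, \qquad \nu \ge \max\{1, k-1\}.
\]
If $k \ge 2$, it follows that $k=2$, $\gam_1=\gam_2=2$, and $\nu=1$. If $k=1$, then $F'^2=0$, and Lemma \ref{lem:schwarz} gives
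\[
2\gam_1 \le 2p_a(F')-2 = K \cdot F' \le 3\gam_1 - 3.
\]
Hence $\gam_1=3$ and $\nu=1$.

In both cases $p_a(F')=4$ and $K \cdot F = 6 = \sum 3(\gam_i-1)$. By Lemma \ref{lem:schwarz}, every component is immersed and totally geodesic. The singular point has delta invariant one and is not a cusp, so it is a node.
\end{proof}

\subsection{Flat surfaces and Teichm\"uller discs}

A \emph{flat surface} $X = (F,\phi)$ is a compact Riemann surface of genus at least $2$ with a nonzero holomorphic quadratic differential. Away from the zeros there are flat charts $\zeta$ with $\phi = d\zeta^2$, unique up to $\zeta \mapsto \pm\zeta + c$. A zero of order $d$ is a cone point of angle $(d+2)\pi$. We write $\|\phi\| = \int_F |\phi|$ for the area.

A \emph{saddle connection} is a straight segment joining zeros, with no zero in its interior. Its displacement in flat charts is its \emph{holonomy}, a vector defined up to sign. A \emph{cylinder} is a maximal annulus of parallel closed geodesics. The cores of distinct parallel cylinders are essential and pairwise nonisotopic.

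The group $\Aff(X)$ of orientation-preserving affine automorphisms embeds in the mapping class group. The derivative $\Aff(X) \to \PSL_2(\bbR)$ has finite kernel and discrete image. For $z$ in the unit disc $\bbD$, the charts $\zeta + z\bar\zeta$ define a new flat surface. This embeds $\bbD$ in Teichm\"uller space as the \emph{Teichm\"uller disc} of $X$, on which $\Aff(X)$ acts through its derivative. We need two known results.

\begin{prop}[Veech \cite{Veech}]\label{prop:veech}
Suppose that the image of $\Aff(X)$ in $\PSL_2(\bbR)$ is a lattice. Then the direction of any saddle connection is fixed by a parabolic element of $\Aff(X)$. The surface decomposes into cylinders in that direction, and a power of any such element is a product of nonzero powers of the Dehn twists in all of these cylinders.
\end{prop}

\begin{prop}[Earle--Kra--Krushkal \cite{EKK}]\label{prop:lift}
A holomorphic map from $\bbD$ to the Teichm\"uller space of $F$ that takes $0$ to the base point lifts to a holomorphic map $z \mapsto \mu_z$, with $\mu_0=0$, into the open unit ball of $L^\infty$ Beltrami differentials on $F$.
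\end{prop}

\subsection{Surfaces without a large pencil}

To pass from Theorem \ref{thm:fibration} to Theorem \ref{thm:main}, we need to know that a surface of large irregularity is fibered. Linear lower bounds on $h^{1,1}$ in the absence of pencils appear in \cite{CP, LP}, but we require faster growth. The choice of basis below is an instance of the method of Kempf and Ness \cite{KN}.

\begin{prop}\label{prop:pencil}
Let $Y$ be a smooth projective surface with irregularity $q \ge 3$ and no fibration over a curve of genus at least $q/2$. Then
\[
h^{1,1}(Y) - 1 \ge \frac{2q^2-q-3}{2\sqrt{q}+3}.
\]
\end{prop}

\begin{proof}
Choose a basis $e_1, \dots, e_q$ of holomorphic $1$-forms. For a complex $q \times q$ matrix $A$, let $\eta(A) \in H^{1,1}(Y)$ be the class of $\sqrt{-1}\sum A_{ij}\, e_i \wedge \bar e_j$. Then
\[
\eta(A)\cdot\eta(A') = \sum A_{ij}A'_{kl}R_{ikjl}, \qquad R_{ikjl} = \int_Y e_i \wedge e_k \wedge \bar e_j \wedge \bar e_l.
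\]

We claim that $\eta(A)^2$ attains a positive minimum on the positive definite Hermitian matrices of determinant one. Let $A$ have eigenvalues $a_1 \ge \dots \ge a_q$. For a basis $e'_i$ obtained from $e_i$ by a unitary matrix,
\[
\eta(A)^2 = 2\sum_{i<k} a_i a_k \|e'_i \wedge e'_k\|^2.
\]
Put $r = \lceil q/2 \rceil$. By the Castelnuovo--de Franchis theorem \cite[Ch.\ IV]{BHPV} and our hypothesis, the forms $e'_1 \wedge e'_2, \dots, e'_1 \wedge e'_r$ cannot all vanish. Compactness of the unitary group gives a constant $c>0$ with $\eta(A)^2 \ge c\, a_1a_r$. Also $a_1^{r-1}a_r^{q-r+1} \ge 1$ and $r-1 < q-r+1$, so $a_1a_r \to \infty$ as $a_1 \to \infty$. The claim follows.

Change basis so that the minimum is attained at the identity matrix $I$. Define an operator $T$ on matrices by $\tr(T(A)A') = \eta(A)\cdot\eta(A')$, so
\[
T(A)_{lk} = \sum_{i,j} A_{ij}R_{ikjl}.
\]
It restricts to a self-adjoint operator on Hermitian matrices. Minimality says that $T(I)$ is a positive multiple of $I$, and we scale the basis so that $T(I) = (q-1)I$.

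By the Hodge index theorem, the other nonzero eigenvalues of $T$ are negative. Call them $-p_1, \dots, -p_m$, where $m \le h^{1,1}-1$, and choose orthonormal Hermitian eigenvectors $H_1, \dots, H_m$. The trace of $T$ is
\[
\sum_{i,j} R_{ijji} = -\eta(I)^2 = -q(q-1),
\]
so $\sum p_s = q^2-1$. With $\epsilon = (q-1)/q$, the spectral decomposition of $T$ reads
\[
R_{ikjl} = \epsilon\,\de_{ij}\de_{kl} - \sum_s p_s (H_s)_{ji}(H_s)_{lk}.
\]
Since $R_{ikjl} = -R_{kijl}$, we obtain
\[
T(A) + \epsilon A = \sum_s p_s H_s A H_s.
\]
The operator $A \mapsto MAM^*$ has trace $|\tr M|^2$. Hence $(T+\epsilon)^3$ has nonnegative trace, and so does $(T+1)^3$. In terms of eigenvalues, this implies
\[
\sum_{s=1}^m (p_s-1)^3 \le q^3+q^2.
\]
For $x \ge -1$ we have $x^3 \ge 3qx - 2q^{3/2}$, since the difference is $(x-\sqrt q)^2(x+2\sqrt q)$. Therefore
\[
3q(q^2-1-m) - 2q^{3/2}m \le q^3+q^2,
\]
which rearranges to $m \ge (2q^2-q-3)/(2\sqrt q+3)$.
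\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:fibration}}\label{sec:proofs}

We begin with Theorem \ref{thm:fibration}. Until its proof is complete, $f : S \to B$ is a fibration of a ball quotient of genus $g \le 4$, and $F$ denotes the class of a fiber.

Regard $B$ as an orbifold, with a cone point of order $m$ under each fiber of multiplicity $m$. Local coordinates on $B$, its canonical bundle $K_B$, and its coverings are understood in the orbifold sense. Let $\Delta \subset B$ be the set of points with nodal fibers, and put
\[
B^\circ = B \smallsetminus \Delta, \qquad \de = \#\Delta, \qquad 2h = \deg K_B, \qquad \omega = K - f^*K_B.
\]
By Lemma \ref{lem:fibers}, $f$ is a smooth family of curves over the orbifold $B^\circ$, and
\begin{equation}\label{eq:euler}
c_2(S) = 4(g-1)h + \de.
\end{equation}

The universal cover of $B^\circ$ is $\bbD$. If $\de=0$, this follows from $h>0$. If $\de>0$, the universal cover is $\bbC$ or $\bbD$. Since the fibers degenerate, it has a nonconstant holomorphic map to Teichm\"uller space, which is a bounded domain, so it is not $\bbC$.

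\begin{lem}\label{lem:II}
There is a holomorphic section $\phi$ of $2\omega - f^*(K_B+\Delta)$ that is nonzero at every node and does not vanish identically on any component of a fiber.
\end{lem}

\begin{proof}
Let $x,y$ be affine coordinates on $\bbB^2$, and let $\nabla$ be their flat connection. For a vector field $v$ tangent to the fibers, set $\phi(v,v) = -df(\nabla_v v)$. A projective change of coordinates alters $\nabla_v v$ by a multiple of $v$. Thus $\phi$ is a well-defined section of $2\omega - f^*K_B$ away from the nodes.

Let $t$ be a local coordinate on $B$, viewed as a local function on $S$. Taking $v = t_y\partial_x - t_x\partial_y$ gives
\[
\phi = H \left(\frac{dx \wedge dy}{dt}\right)^{2} \otimes \partial_t, \qquad H = t_{xx}t_y^2 - 2t_{xy}t_xt_y + t_{yy}t_x^2,
\]
so $\phi$ extends over the nodes.

The section vanishes on a component of a fiber exactly when that component is locally a line, that is, totally geodesic. This never happens for a multiple of a smooth curve $C$, since there $K \cdot C = 2(\gam-1) < 3(\gam-1)$. It always happens for a nodal fiber, by Lemma \ref{lem:fibers}. We can therefore regard $\phi$ as a section of $2\omega - f^*(K_B+\Delta)$. Near a nodal fiber $t=0$, its coefficient is now $H/t$.

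At a node the two branches lie in lines, which we take as the coordinate axes. Then $t = xyu$ with $u(0) \ne 0$, and $H = -2u(0)^3xy$ up to terms of degree at least three. Thus $H/t$ is nonzero at the node. Every component of a nodal fiber passes through the node, so the lemma follows.
\end{proof}

Evaluating $\phi$ on a local generator of $K_B+\Delta$ gives a nonzero quadratic differential on each fiber. Pull the family back to the universal cover $\bbD$ of $B^\circ$. We write $F_z$ for the fiber over $z$, put $\phi_z = \phi(dz)$, and let $X = (F_0,\phi_0)$.

\begin{prop}\label{prop:teich}
There is a constant $\theta$ with $|\theta|=1$ such that, for all $z \in \bbD$, the marked flat surface $(F_z,\phi_z)$ is obtained from $X$ by replacing each flat chart $\zeta$ with $\zeta + \theta z\bar\zeta$.
\end{prop}

\begin{proof}
Consider
\[
u(z) = \frac{\|\phi_z\|}{1-|z|^2}.
\]
Up to a constant factor, this is the area of $\phi$ evaluated on a cotangent vector of hyperbolic length one. It is therefore unchanged by M\"obius changes of coordinate, and descends to a continuous function on $B^\circ$. Near a point $t=0$ of $\Delta$, the area of $\phi(dt/t)$ is $O(\log(1/|t|))$, and the hyperbolic length of $dt/t$ is comparable to $\log(1/|t|)$. Hence $u$ is bounded.

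Lift the classifying map to Beltrami differentials $\mu_z$ using Proposition \ref{prop:lift}. The Schwarz lemma gives $\|\mu_z\|_\infty \le |z|$. Uniformize $F_0$ by the upper half-plane $\bbH$, and let $w_z$ be the normalized quasiconformal map of the plane with coefficient $\mu_z$ on $\bbH$ and $0$ elsewhere. The domains $w_z(\bbH)$ uniformize our holomorphic family \cite{Bers}, so $\phi_z = \phi_z(w)\,dw^2$ with $\phi_z(w)$ holomorphic in both variables.

The map $w_z$ depends holomorphically on $z$, locally uniformly, and so does $\partial w_z$ in $L^2_{\mathrm{loc}}$ \cite{AhlforsBers}. Therefore
\[
Q_z = (\phi_z \circ w_z)(\partial w_z)^2
\]
is an $L^1$ quadratic differential on $F_0$ depending holomorphically on $z$, with $Q_0 = \phi_0$. In particular,
\[
\Phi(z) = \int_{F_0} Q_z\,\frac{|\phi_0|}{\phi_0}
\]
is holomorphic. Changing variables by $w_z$ gives
\begin{equation}\label{eq:area}
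\|\phi_z\| = \int_{F_0} |Q_z|(1-|\mu_z|^2) \ \ge\ (1-|z|^2)\int_{F_0}|Q_z| \ \ge\ (1-|z|^2)\,|\Phi(z)|.
\end{equation}
Thus $u \ge |\Phi|$, with equality at the origin. Any point of $\bbD$ can be taken as the origin, so $u$ is subharmonic. A bounded subharmonic function on a compact curve minus finitely many points is constant, so $u$ is constant.

By the maximum principle, $\Phi$ is the positive constant $u(0)$, and equality holds throughout \eqref{eq:area}. The second equality shows that $Q_z|\phi_0|/\phi_0$ is real almost everywhere. A holomorphic map into $L^1$ with real values is constant, so $Q_z = \phi_0$ for all $z$. The first equality now gives $|\mu_z| = |z|$ almost everywhere.

Let $U \subset F_0$ be a small disc away from the zeros, with flat coordinate $\zeta$. For small $z$, extend $\zeta$ to flat coordinates for $\phi_z$ depending holomorphically on $z$, and let $W_z$ be $w_z$ written in these coordinates. The identity $Q_z=\phi_0$ says that $\partial W_z = \pm 1$ almost everywhere. This is again real and holomorphic in $z$, so $\partial W_z = 1$. By Weyl's lemma, $W_z - \zeta$ is antiholomorphic. Hence $\mu_z = \bar\partial W_z$ is antiholomorphic of constant modulus, so it is constant on $U$. By analytic continuation in $z$, it is constant on $U$ for every $z \in \bbD$.

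The complement of the zeros is connected, so $\mu_z = c(z)|\phi_0|/\phi_0$ with $c$ holomorphic and $|c(z)|=|z|$. Thus $c(z) = \theta z$. Finally, $d(\zeta+\theta z\bar\zeta)^2$ and $\phi_z$ are quadratic differentials on $F_z$ whose pullbacks to $F_0$ both have $(2,0)$-part $\phi_0$, so they are equal.
\end{proof}

Each deck transformation of $\bbD \to B^\circ$ identifies fibers, and preserves their quadratic differentials up to scale. By Proposition \ref{prop:teich}, the monodromy therefore identifies the deck group with a subgroup $G$ of $\Aff(X)$, acting on the Teichm\"uller disc with quotient $B^\circ$. The image of $G$ in $\PSL_2(\bbR)$ is a lattice. In particular, $G$ has finite index in $\Aff(X)$, and Proposition \ref{prop:veech} applies.

\begin{lem}\label{lem:cylinder}
We have $\de>0$ and $g=4$. In the direction of any saddle connection, $X$ consists of a single cylinder, and the affine Dehn twist in this cylinder generates the stabilizer of that direction in $G$.
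\end{lem}

\begin{proof}
Saddle connections exist, and by Proposition \ref{prop:veech} the direction of each one represents a cusp of $B^\circ$. Hence $\de>0$, and $g=4$ by Lemma \ref{lem:fibers}.

The stabilizer of the direction is generated by the monodromy around a point of $\Delta$. Since $S$ is smooth and the fiber has one node, this is a single Dehn twist. A power of it twists nontrivially in every cylinder in the given direction. So there is only one cylinder, and its core is the vanishing cycle.
\end{proof}

\begin{lem}\label{lem:zeros}
All zeros of $\phi_0$ have the same order $d$, and $\de = dh$.
\end{lem}

\begin{proof}
Let $Z = \sum d_jZ_j$ be the divisor of $\phi$ on $S$. By Lemma \ref{lem:II}, it has no vertical components and avoids the nodes. We claim that the curves $Z_j$ are smooth, disjoint, and \'etale over $B$. It suffices to show that distinct zeros of $\phi$ on a fiber never come together as the fiber varies. Over $B^\circ$, this is immediate from Proposition \ref{prop:teich}.

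To approach a point of $\Delta$, let $z$ move along a radius toward a parabolic fixed point. For the standard coordinate $t$ at the cusp, $\phi(dt/t)$ is a constant multiple of $(1-|z|)^{-2}\phi_z$ along this radius. Up to a constant, its flat charts are
\[
\frac{\zeta+\theta z\bar\zeta}{1-|z|}.
\]
These linear maps shorten no vector, so the flat distance between distinct zeros stays bounded below. Two zeros tending to the same smooth point of the nodal fiber would have flat distance tending to zero. This proves the claim.

Put $n_j = Z_j \cdot F$, so that $\sum d_jn_j = 12$ and $Z_j$ has genus $hn_j+1$. Numerically, $Z \equiv 2K - (6h+\de)F$. By \eqref{eq:invariants} and \eqref{eq:euler},
\[
K \cdot Z = 6(12h+\de) - 6(6h+\de) = 36h.
\]
On the other hand, Lemma \ref{lem:schwarz} gives $K \cdot Z_j \le 3hn_j$, and these bounds, weighted by $d_j$, add up to $36h$. Hence $K \cdot Z_j = 3hn_j$ for every $j$, and $Z_j^2 = -hn_j$ by adjunction. Since the $Z_j$ are disjoint,
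\[
-d_jhn_j = Z \cdot Z_j = 6hn_j - (6h+\de)n_j = -\de n_j.
\]
Thus $d_jh = \de$ for all $j$.
\end{proof}

Let $n = 12/d$ be the number of zeros of $\phi_0$, and put $p = d+2$.

\begin{lem}\label{lem:tiling}
After a linear change of the flat charts, $X$ is obtained from a horizontal ring of $N = n+6$ unit squares, indexed in order by $\bbZ/N$, as follows. For fixed-point-free involutions $\al$ and $\beta$ of $\bbZ/N$, glue the top of square $i$ to the top of square $\al(i)$, and its bottom to the bottom of square $\beta(i)$, by half-turns. Moreover:
\begin{enumerate}
\item[(a)] All cycles of $i \mapsto \al(i)+1$ and of $i \mapsto \beta(i)+1$ have length $p$.
\item[(b)] $\al(i)-i$ and $\beta(i)-i$ are odd for all $i$.
\item[(c)] For every $k$, the involutions $\al$ and $i \mapsto \beta(i-k)+k$ generate a transitive group on $\bbZ/N$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L \subset \bbR^2$ be the group generated by the holonomies of saddle connections. Fix the direction of one saddle connection. All zeros lie on the boundary of the single cylinder in that direction, so the transverse components of the vectors of $L$ are exactly the integer multiples of its height. Using two directions, we see that $L$ is a lattice.

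Normalize so that $L = \bbZ^2$ and the horizontal direction is that of a saddle connection. Triangulating $X$ by saddle connections gives charts in which the zeros are lattice points and the transition maps preserve the unit grid. Thus $X$ is tiled by some number $N$ of unit squares. In the direction of any saddle connection, the closed geodesics have holonomy $N$ times a primitive vector, and the affine Dehn twist is the $N$th power of a primitive parabolic in $\PSL_2(\bbZ)$.

Since $G$ preserves $L$, the orbifold $B^\circ$ covers $\bbH/\PSL_2(\bbZ)$. By Lemma \ref{lem:cylinder}, each of its $\de$ cusps has width $N$. Comparing Euler characteristics gives $2h+\de = N\de/6$. Since $\de = dh$, we get $N = 6+12/d = n+6$.

There are $np/2 = N$ horizontal saddle connections. Their lengths are integers with sum $N$, so all have length one. Therefore every vertex of the tiling is a zero. In particular, each direction $(k,1)$ is that of a saddle connection.

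If a top edge were glued to a bottom edge, the segment joining their midpoints would be a closed geodesic with primitive holonomy $(k,1)$, which is impossible. No edge is glued to itself, since $\phi_0$ has no poles. This gives $\al$ and $\beta$. The left end of the top of square $i$ is identified with the left end of the top of square $\al(i)+1$, and similarly for $\beta$. Since every cone angle is $p\pi$, we get (a).

The same argument shows that each boundary circle of the vertical cylinder is glued to itself, so its core separates $X$. This core meets the horizontal core once in each square, and consecutive crossings must have opposite signs. It runs through squares $i$ and $\al(i)$ in opposite directions, and likewise through squares $i$ and $\beta(i)$. This proves (b).

Finally, consider the $N$ segments of holonomy $(k,1)$ joining midpoints of bottom edges to midpoints of top edges. They form a union of closed geodesics, each with holonomy $N(k,1)$, and hence a single closed geodesic. This is (c).
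\end{proof}

\begin{lem}\label{lem:combinatorics}
We have $n=4$, $d=3$, and $N=10$. Up to exchanging $\al$ and $\beta$ and conjugating each by a translation, $\al(i) = i+5$ and $\beta(i) = i + 3(-1)^i$.
\end{lem}

\begin{proof}
Conditions (a)--(c) are preserved by the operations in the statement. By (b), the permutation $i \mapsto \al(i)+1$ preserves parity. So by (a), $p$ divides $N/2 = np/4$. Hence $4$ divides $n$, and $(n,p,N)$ is $(4,5,10)$ or $(12,3,18)$.

Call the pairs $\{i,\al(i)\}$ the \emph{chords} of $\al$, and measure their lengths by cyclic distance in $\bbZ/N$. Do the same for $\beta$. All lengths are odd by (b), and none equals $1$ by (a). By (c), no length occurs for both $\al$ and $\beta$.

If $N=10$, the only lengths are $3$ and $5$. So all chords of one involution have length $5$, and all chords of the other have length $3$. The latter is one of the two perfect matchings of the cycle $0,3,6,\dots$, which gives the stated form.

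It remains to exclude $N=18$. We may assume that $\al$ has no chord of length $3$. By (a), the values of $\al(i)-i$ along each of the six $3$-cycles have sum $-3$ modulo $18$. The possible unordered triples of values are
\[
(5,5,5), \qquad (7,13,13), \qquad (9,11,13), \qquad (11,11,11).
\]
Suppose they occur $a_1, a_2, a_3, a_4$ times, respectively. Opposite values occur equally often, and the value $9$ occurs an even number of times. Thus
\[
3a_1 = 2a_2+a_3, \qquad a_2 = a_3+3a_4, \qquad a_1+a_2+a_3+a_4 = 6,
\]
with $a_3$ even. The solutions are $(2,3,0,1)$ and $(2,2,2,0)$. In either case $\al$ has chords of lengths $5$ and $7$, so $\beta$ has only lengths $3$ and $9$.

The possible triples for $\beta$ are then $(3,3,9)$, $(3,15,15)$, and $(9,9,15)$. The values $3$ and $15$ occur equally often, so $\beta$ has chords of both lengths. It follows that $a_3=0$.

A cycle of type $(5,5,5)$ or $(11,11,11)$ is a full residue class $r$ modulo $6$, which $\al$ exchanges with the class $r-1$. There are three such cycles, so these pairs of classes partition $\bbZ/6$. After a translation, $\al(i) = i+11$ for $i \equiv 1$ and $\al(i) = i+5$ for $i \equiv 3,5 \pmod 6$. In particular, $\al$ has the chords
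\begin{equation}\label{eq:chords}
\{0,7\}, \qquad \{11,16\}, \qquad \{2,15\}.
\end{equation}

The involution $\beta$ preserves residues modulo $3$ and reverses parity. Condition (a) says that
\begin{equation}\label{eq:rule}
\beta(\beta(i)+1) = \beta(i-1)-1 \qquad \text{for all } i.
\end{equation}
Translate $\beta$ so that $\beta(1)=4$, and put $x = \beta(2) \in \{5,11,17\}$. Taking $i=2$ and then $i=3$ in \eqref{eq:rule} gives $\beta(3) = x+1$ and $\beta(x+2) = x-1$. The latter contradicts $\beta(1)=4$ unless $x=11$. So $\beta$ has the chords $\{1,4\}$, $\{2,11\}$, $\{3,12\}$, $\{10,13\}$, and by elimination $\{7,16\}$.

Now $\beta(0)$ is $15$ or $9$. If it is $15$, then $\beta$ has the chords
\begin{equation}\label{eq:chords2}
\{7,16\}, \qquad \{2,11\}, \qquad \{0,15\}.
\end{equation}
If it is $9$, then $\{6,15\}$ is a chord by elimination. Translation by $-4$ takes $\{2,11\}$, $\{6,15\}$, $\{1,4\}$ to the chords \eqref{eq:chords2}. In either case, \eqref{eq:chords} and \eqref{eq:chords2} show that $\al$ and a translate of $\beta$ both preserve $\{0,2,7,11,15,16\}$. This contradicts (c).
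\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibration}]
Lemma \ref{lem:cylinder} shows that $g \ge 4$, so suppose $g=4$. The reduced divisor of $\phi$ has intersection number $n=4$ with $F$. The multiplicity of any fiber therefore divides both $4$ and $g-1=3$. So there are no multiple fibers, and $h = b-1$. Then $\de = 3(b-1) > 0$, and \eqref{eq:euler} gives $c_2(S) = 15(b-1)$. We saw in the proof of Lemma \ref{lem:tiling} that cores of cylinders separate $X$. Hence the nodal fibers are reducible, and their form follows from the proof of Lemma \ref{lem:fibers}.

Both involutions in Lemma \ref{lem:combinatorics} commute with $i \mapsto i+2$. This shift defines an automorphism $\sig$ of $X$ of order $5$ with trivial derivative, so $\sig$ is holomorphic on every $F_z$. The quotient consists of two squares. It is a sphere with four cone points of angle $\pi$, and the four zeros lie over them. Thus
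\[
F_z : \quad y^5 = \prod_{j=1}^4 (x-x_j)^{m_j}, \qquad m_j \not\equiv 0, \quad \sum m_j \equiv 0 \pmod 5.
\]
Each partition of the four points into two pairs is given by a cylinder on the sphere. Its preimage is connected by Lemma \ref{lem:cylinder}, so $m_i+m_j \not\equiv 0$ for $i \ne j$. After multiplying the exponents by a unit, they all lie in $\{1,2\}$, and hence they are $1,1,1,2$. Moving the last point to infinity gives $y^5 = x(x-1)(x-\lam)$.

Next we show that $q(S)=b$. It suffices to show that the space $W \subset H^1(X,\bbQ)$ of classes with finite $G$-orbit is zero. The action of $\sig$ makes $H^1(X,\bbQ)$ a two-dimensional vector space over $\bbQ(\zeta_5)$. Since $G$ has finite index in $\Aff(X)$, the subspace $W$ is $\sig$-invariant. By the theorem of the fixed part \cite[\S 4.1]{Deligne}, it is a sub-Hodge structure of $H^1(F_z,\bbQ)$ whose Hodge decomposition is independent of $z$.

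If $W \ne 0$, its symplectic complement is a sub-Hodge structure of dimension at most one over $\bbQ(\zeta_5)$. The complex eigenspaces of $\sig$ on that complement are then lines, each of pure Hodge type, so its Hodge decomposition is also independent of $z$. By the Torelli theorem, all the $F_z$ are isomorphic. This is false, so $W=0$.

Finally, let $f' : S' \to B'$ be a second fibration of genus $4$ of a ball quotient. Translating one involution relative to the other in Lemma \ref{lem:combinatorics} amounts to a shear, and a half-turn exchanges the top and bottom of the ring. So $X$ is unique up to orientation-preserving affine equivalence. The smooth parts of $f$ and $f'$ are therefore quotients of the same family over the same Teichm\"uller disc, by finite index subgroups $G$ and $G'$ of $\Aff(X)$.

By Lemma \ref{lem:cylinder}, $G$ and $G'$ have the same cusp stabilizers. Hence the compactification of $\bbD/(G \cap G')$ is \'etale over both $B$ and $B'$. The pullbacks of $S$ and $S'$ to this curve are birational minimal surfaces of general type, so they are isomorphic. Taking $S' = S_0$ completes the proof.
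\end{proof}

We can now prove the main inequality.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Pull back the fibration of $S_0$ by a connected \'etale cover of degree $q-1$ of its base. This gives a ball quotient with a fibration of genus $4$ over a curve of genus $q$. By Theorem \ref{thm:fibration}, it has irregularity $q$ and $c_2 = 15(q-1)$. The same theorem gives equality in \eqref{eq:main} for every ball quotient with a fibration of genus $4$.

Now suppose that $q \ge 70$ and $S$ has no fibration of genus $4$. Since $16(q-5) > 15(q-1)$, it remains to prove that $c_2 \ge 16(q-5)$.

First assume that $S$ has a fibration of genus $g$ over a curve of genus $b \ge q/2$. Then $g \ge 5$ by Theorem \ref{thm:fibration}. We also have
\[
c_2 \ge 4(g-1)(b-1), \qquad q \le b+g-1.
\]
The first inequality holds for every fibration \cite[Ch.\ III, \S 11]{BHPV}. The second holds unless $S$ is birational to a product of curves \cite{Beauville}, which is excluded by $K^2 = 9\chi$. If $q-b \le 4$, then $c_2 \ge 16(b-1) \ge 16(q-5)$. Otherwise $q-b$ and $b-1$ are both at least $4$ and have sum $q-1$, so
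\[
c_2 \ge 4(q-b)(b-1) \ge 16(q-5).
\]

If there is no such fibration, Proposition \ref{prop:pencil} applies. Suppose that $c_2 < 16(q-5)$. Then \eqref{eq:invariants} gives
\[
\frac{2q^2-q-3}{2\sqrt q+3} \le h^{1,1}-1 = \frac{c_2}{3}+2q-1 < \frac{22q-83}{3}.
\]
With $x = \sqrt q$, this says that
\[
6x^4 - 44x^3 - 69x^2 + 166x + 240 < 0.
\]
This polynomial is increasing for $x \ge 8$ and is positive at $x = 25/3 < \sqrt{70}$. We have a contradiction, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:volume} and \ref{cor:free}]
The first corollary follows from Theorems \ref{thm:main} and \ref{thm:fibration}, since $b_1 = 2q$.

For the second, suppose that $\pi_1(S)$ maps onto a free group of rank $r \ge 2$. Then $H^1(S,\bbR)$ has an $r$-dimensional subspace on which the cup product vanishes. By Catanese's isotropic subspace theorem \cite{Catanese}, $S$ fibers over a curve of genus $b \ge r$. By Theorem \ref{thm:fibration}, either the fibers have genus $4$, in which case $c_2 = 15(b-1)$ and $S$ is commensurable with $S_0$, or they have genus at least $5$ and $c_2 \ge 16(b-1)$. Conversely, the fundamental group of the example with $q=r$ maps onto a surface group of genus $r$, and hence onto a free group of rank $r$.
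\end{proof}

\begin{rem}
Theorem \ref{thm:main} shows that $1/5$ is the largest limit of $q/\chi$ along a sequence of ball quotients with $\chi \to \infty$. It also shows that this value is isolated, since no such limit lies strictly between $3/16$ and $1/5$. We do not know the next limit. Finding it would require understanding fibrations of genus $5$ and higher, where the Schwarz lemma no longer forces the singular fibers to be totally geodesic.
\end{rem}

\begin{rem}
We do not expect the threshold $70$ to be optimal. A ball quotient violating \eqref{eq:main} has $q \le 69$ and $c_2 < 1020$, so there are only finitely many. It would be interesting to know whether any has irregularity greater than $7$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AB} M.~Abdalla and G.~Brown. An infinite family of non-cyclic 1-cylinder pillowcase-tiled surfaces. arXiv:2510.18255.

\bibitem{AhlforsBers} L.~Ahlfors and L.~Bers. Riemann's mapping theorem for variable metrics. \emph{Ann. of Math.} 72 (1960).

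\bibitem{AW} P.~Apisa and A.~Wright. Generalizations of the Eierlegende-Wollmilchsau. arXiv:2011.09452.

\bibitem{BGS} W.~Ballmann, M.~Gromov, and V.~Schroeder. \emph{Manifolds of nonpositive curvature}. Birkh\"auser, 1985.

\bibitem{BHPV} W.~Barth, K.~Hulek, C.~Peters, and A.~Van de Ven. \emph{Compact complex surfaces}. Second edition, Springer, 2004.

\bibitem{BC} I.~Bauer and F.~Catanese. A volume maximizing canonical surface in 3-space. \emph{Comment. Math. Helv.} 83 (2008).

\bibitem{Beauville} A.~Beauville. L'in\'egalit\'e $p_g \ge 2q-4$ pour les surfaces de type g\'en\'eral. Appendix to a paper of O.~Debarre, \emph{Bull. Soc. Math. France} 110 (1982).

\bibitem{Bers} L.~Bers. Fiber spaces over Teichm\"uller spaces. \emph{Acta Math.} 130 (1973).

\bibitem{CKY} D.~Cartwright, V.~Koziarz, and S.-K.~Yeung. On the Cartwright--Steger surface. arXiv:1412.4137.

\bibitem{Catanese} F.~Catanese. Moduli and classification of irregular Kaehler manifolds (and algebraic varieties) with Albanese general type fibrations. \emph{Invent. Math.} 104 (1991).

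\bibitem{CCZ} F.~Catanese, P.~Corvaja, and U.~Zannier. Fibred algebraic surfaces and commutators in the symplectic group. arXiv:1906.05806.

\bibitem{CD} F.~Catanese and M.~Dettweiler. Vector bundles on curves coming from variation of Hodge structures. arXiv:1505.05064.

\bibitem{CP} A.~Causin and G.~P.~Pirola. Hermitian matrices and cohomology of K\"ahler varieties. \emph{Manuscripta Math.} 121 (2006).

\bibitem{Deligne} P.~Deligne. Th\'eorie de Hodge, II. \emph{Publ. Math. IH\'ES} 40 (1971).

\bibitem{DM} P.~Deligne and G.~D.~Mostow. Monodromy of hypergeometric functions and non-lattice integral monodromy. \emph{Publ. Math. IH\'ES} 63 (1986).

\bibitem{DR} A.~D\v{z}ambi\'c and X.~Roulleau. On the cohomology of Stover surface. arXiv:1410.8657.

\bibitem{EKK} C.~J.~Earle, I.~Kra, and S.~L.~Krushkal. Holomorphic motions and Teichm\"uller spaces. \emph{Trans. Amer. Math. Soc.} 343 (1994), 927--948.

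\bibitem{Hirzebruch} F.~Hirzebruch. Arrangements of lines and algebraic surfaces. In \emph{Arithmetic and geometry, Vol.~II}. Birkh\"auser, 1983.

\bibitem{HLZ} T.~Hu, X.~L\"u, and K.~Zuo. Maximal destabilization of direct image sheaves, Arakelov equality and Kobayashi geodesics. arXiv:2611.39609.

\bibitem{Ishida} M.-N.~Ishida. The irregularities of Hirzebruch's examples of surfaces of general type with $c_1^2 = 3c_2$. \emph{Math. Ann.} 262 (1983).

\bibitem{Kapovich} M.~Kapovich. On normal subgroups in the fundamental groups of complex surfaces. Preprint, 1998.

\bibitem{KN} G.~Kempf and L.~Ness. The length of vectors in representation spaces. In \emph{Algebraic geometry}, Lecture Notes in Math. 732. Springer, 1979.

\bibitem{LP} R.~Lazarsfeld and M.~Popa. Derivative complex, BGG correspondence, and numerical inequalities for compact K\"ahler manifolds. \emph{Invent. Math.} 182 (2010).

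\bibitem{Liu} K.~Liu. Geometric height inequalities. \emph{Math. Res. Lett.} 3 (1996).

\bibitem{Moller} M.~M\"oller. Variations of Hodge structures of a Teichm\"uller curve. \emph{J. Amer. Math. Soc.} 19 (2006).

\bibitem{Hurwitz} M.~Stover. Hurwitz ball quotients. \emph{Math. Z.} 278 (2014).

\bibitem{Stover} M.~Stover. On general type surfaces with $q=1$ and $c_2 = 3p_g$. arXiv preprint, 2017.

\bibitem{Veech} W.~Veech. Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards. \emph{Invent. Math.} 97 (1989).

\bibitem{YY} T.~Yamazaki and M.~Yoshida. On Hirzebruch's examples of surfaces with $c_1^2 = 3c_2$. \emph{Math. Ann.} 266 (1984).

\end{thebibliography}

\end{document}
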